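\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\res}{res}

\begin{document}
\title{Probabilistic enumeration of $d$-generator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
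Fix $d\ge2$. The number of $d$-generator groups of order $p^n$ is known to lie between $p^{(d-1)n^2/4+o(n^2)}$ and $p^{(d-1)n^2/2+o(n^2)}$. We close this gap by showing that the upper bound is attained. We also find the leading term for all other orders: there are $n^{o(\log n)}\prod_p p^{(d-1)\alpha_p^2/2}$ groups with $d$ generators and order $n=\prod_p p^{\alpha_p}$. Consequently the free group of rank $d$ has $n^{((d-1)/2+o(1))\log_2 n}$ normal subgroups of index at most $n$. The lower bound comes from random bilinear maps. Such a map may be very unlikely to define a group of the required kind, but it is even less likely to be degenerate.
\end{abstract}

\maketitle

\section{Introduction}

For $d\ge2$, let $f_d(n)$ be the number of isomorphism classes of groups of order $n$ that can be generated by $d$ elements, and let $a_d(n)$ be the number of normal subgroups of index $n$ in the free group of rank $d$. Since
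\begin{equation}\label{eq:fa}
f_d(n)\le a_d(n)\le n^d f_d(n),
\end{equation}
counting $d$-generator groups amounts to finding the normal subgroup growth of the free group. Throughout the paper $d$ is fixed, and implied constants may depend on it.

If the number of generators is unrestricted, there are $p^{(2/27+o(1))n^3}$ groups of order $p^n$, by Higman~\cite{Hig60} and Sims~\cite{Sim65}. Pyber~\cite{Pyb93} extended the upper bound to arbitrary orders, and \cite{LQ26,SX26} contain recent progress. With $d$ generators the leading constant has not been known. McIver and Neumann~\cite{MN87} showed that $\log_p f_d(p^n)=O(n^2)$, and Mann~\cite{Man98} showed that this is the right order of magnitude. Confirming a conjecture of Mann and Pyber, Lubotzky~\cite{Lub01} proved that $f_d(n)\le n^{O(\log n)}$ for all $n$. See \cite{BNV07,LS03} for accounts of this work. To our knowledge the sharpest estimates for $p$-groups are those of Jaikin-Zapirain~\cite{Jai04}:
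\[
p^{\frac14(d-1)n^2+o(n^2)}\le f_d(p^n)\le p^{\frac12(d-1)n^2+o(n^2)}.
\]
They leave open whether $n^{-2}\log_p f_d(p^n)$ converges, and to what. We settle this problem.

\begin{theorem}\label{th:p}
For each prime $p$ and $n\ge3$,
\[
f_d(p^n)=p^{\frac12(d-1)n^2+O(n^2/\log\log n)},
\]
where the implied constant depends only on $d$.
\end{theorem}

The new part is the lower bound. The classical way to obtain one, going back to Higman, is to count subspaces of a single central layer of the free group. We work with about $\log\log n$ consecutive layers and describe their quotients by bilinear maps, which we choose at random. Here we follow Eberhard and Sabatini~\cite{ES25}, who constructed extremal $p$-groups from random alternating maps, controlling degeneracy by a union bound over subspaces. The idea has its origin in work of Ol'shanskii~\cite{Ols78}. In their setting every map defines a group, whereas our maps must satisfy a large system of polynomial equations. A theorem of Warning shows that they do so with probability at least $p^{-o(n^2)}$. This is enough, because the union bound makes degeneracy less likely still.

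Direct products of these $p$-groups give the leading term for every order.

\begin{theorem}\label{th:all}
As $n=\prod_p p^{\alpha_p}$ tends to infinity,
\[
f_d(n)=n^{o(\log n)}\prod_p p^{\frac12(d-1)\alpha_p^2}.
\]
In particular, the number of $d$-generator groups of order at most $n$, and the number of normal subgroups of index at most $n$ in the free group of rank $d$, are both
\[
n^{\left(\frac{d-1}2+o(1)\right)\log_2 n}.
\]
\end{theorem}

For the upper bound we count chief series by means of second cohomology, as in \cite{Lub01}. What is needed in addition is a cohomological estimate with the exact constant $d-1$ (Proposition~\ref{prop:hom}). This uses the classification of finite simple groups. Theorem~\ref{th:p} does not.

\section{Upper bounds for $d$-generator groups}

\subsection{$p$-groups}

We include the short proof of the known upper bound.

\begin{lemma}\label{lem:upper}
$a_d(p^n)\le p^{(d-1)\binom n2+dn}$.
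\end{lemma}

\begin{proof}
Let $F$ be free of rank $d$ and let $G=F/N$ have order $p^i$. Then $N/[N,F]\cong\Z^d\oplus H_2(G,\Z)$, and $|H_2(G,\Z)|\le|G|^{d-1}$ by Gasch\"utz, Neub\"user and Yen~\cite{GNY67}. So $N/[N,F]$ has at most $p^{d+(d-1)i}$ subgroups of index $p$. Every normal subgroup of index $p^{i+1}$ arises in this way from some $N$, and the lemma follows by induction.
\end{proof}

\subsection{Arbitrary finite groups}

We use the following consequences of the classification.

\begin{theorem}\label{th:cfsg}
Let $H$ be a finite group and $M$ a faithful simple $\F_pH$-module.
\begin{enumerate}
\item \textup{(Guralnick--Hoffman \cite{GH98})} $\dim H^1(H,M)\le\frac12\dim M$.
\item \textup{(Guralnick--Kantor--Kassabov--Lubotzky \cite{GKKL07})} $\dim H^2(H,M)\le18.5\dim M$.
\end{enumerate}
\end{theorem}

We also use the standard facts that a nonabelian finite simple group $S$ is $2$-generated, that $|H_2(S,\Z)|$ divides $|S|$, that $H_2(\SL_2(2^e),\Z)=0$ for $e\ge3$, and that there are at most two simple groups of each order.

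In this subsection $F$ is the free \emph{profinite} group of rank $d$, and maps and cohomology are continuous. For a finite group $X$, write $\nu(X)$ for the exponent of the prime $p$ in $|X|$. If a closed normal subgroup $R$ acts trivially on a discrete torsion $F$-module $D$, let $\Hom_F(R,D)$ be the group of $F$-equivariant homomorphisms $R\to D$. There is an exact sequence
\begin{equation}\label{eq:infres}
0\to H^1(F/R,D)\to H^1(F,D)\to\Hom_F(R,D)\to H^2(F/R,D).
\end{equation}
Since $F$ is free, $H^1(F,D)$ is the quotient of $D^d$ by a copy of $D/D^F$.

\begin{proposition}\label{prop:hom}
For each $\varepsilon>0$ there is $C=C(d,\varepsilon)$ with the following property. If $G=F/N$ is finite, $p$ is a prime, and $M$ is a simple $\F_pG$-module of dimension $m$, then
\[
\dim\Hom_F(N,M)\le m\bigl((d-1)\nu(G)+\varepsilon\log_2|G|+C\bigr).
\]
\end{proposition}

For small $M$ we will replace $M$ by a divisible module, which plays the part of the integral coefficients in Lemma~\ref{lem:upper}. So let $D$ be either $M$ itself, or $(\Q_p/\Z_p)^m$ with an action $F\to\GL_m(\Z_p)$ lifting the action on $M$. In both cases $D[p]=M$. Put
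\[
R_0=C_F(D),\qquad \Gamma=F/R_0,\qquad N_0=N\cap R_0.
\]
Let $\tau$ be the sum of $\nu(A)$ over the $F$-isomorphism classes of chief factors $A$ of finite quotients of $\Gamma$. If $D=M$ then $\tau\le\nu(\Gamma)$. In the divisible case $\tau$ is still finite, because $\Gamma$ has an open normal pro-$p$ subgroup.

For a homomorphism $f$ of abelian groups with finite kernel and cokernel, put $\chi(f)=\nu(\coker f)-\nu(\ker f)$. This is additive under composition.

\begin{lemma}\label{lem:index}
The restriction map $\res\colon\Hom_F(R_0,D)\to\Hom_F(N_0,D)$ has finite kernel and cokernel, and
\[
\chi(\res)\le m\bigl((d-1)\nu(R_0/N_0)+\tau+\theta+O(1)\bigr),
\]
where $\theta=\log|G|/\log|M|$ if $D=M$, and $\theta=0$ if $D$ is divisible.
\end{lemma}

\begin{proof}
Choose an $F$-chief series $R_0>R_1>\dots>R_l=N_0$ with factors $A_i=R_i/R_{i+1}$, and let $\res_i$ be restriction from $R_i$ to $R_{i+1}$. The kernel of $\res_i$ is $\Hom_F(A_i,D)$.

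Let $\cE(A)$ be the group, under Baer sum, of classes of central extensions $D\to E\to A$ equipped with a compatible action of $F$. Forgetting the action gives an exact sequence
\[
0\to H^1(F,\Hom(A,D))\to\cE(A)\to H^2(A,D)^F.
\]
Each $\phi\in\Hom_F(R_{i+1},D)$ defines an element
\[
E_\phi=(R_i\times D)/\{(r,-\phi(r)):r\in R_{i+1}\}
\]
of $\cE(A_i)$, which is trivial exactly when $\phi$ extends equivariantly to $R_i$. This identifies $\coker\res_i$ with a subgroup $\cK_i\le\cE(A_i)$.

If $A_i$ is abelian of order prime to $p$, then $\res_i$ is an isomorphism. If $A_i=S^t$ with $S$ nonabelian simple, then $\res_i$ is injective. In this case $\cE(A_i)$ embeds in $\Hom_F(H_2(S,\Z)^t,D)$, and hence in $\Hom(H_2(S,\Z),D)$, so
\begin{equation}\label{eq:nonab}
\chi(\res_i)\le m\,\nu(H_2(S,\Z))\le m\,\nu(A_i).
\end{equation}

We treat the remaining factors one isomorphism class at a time. Let $A$ be a simple $\F_pF$-module of dimension $a$, occurring as $A_i$ for $i=i_1<\dots<i_k$. Put
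\[
X=\Hom(A,M),\qquad e=\dim\End_F(A),\qquad b=\dim\Hom_F(A\wedge A,M),
\]
and let $s$ be the multiplicity of $A$ in the socle of $X$. Then
\begin{equation}\label{eq:b}
b\le\dim\Hom_F(A\otimes A,M)=se\le me.
\end{equation}
Let $h=\dim H^1(F,X)=(d-1)am+\dim X^F$. Let $\pi=\dim\Ext_\Z(A,D)^F$, which is $\dim X^F$ if $D=M$ and $0$ if $D$ is divisible. The abelian extensions form a subgroup $\cE^{\rm ab}\le\cE(A)$ with $\nu(\cE^{\rm ab})\le h+\pi$. Taking commutators shows that its index is at most $p^b$.

For $i\ge i_1$, let $\cE_i\le\cE(A)$ consist of the extensions on which $R_i$ acts trivially. These subgroups increase with $i$. For $i\in\{i_1,\dots,i_k\}$, the group $R_i$ acts on $E_\phi$ by inner automorphisms, through the surjection $R_i\to A$. Therefore $\cK_i\le\cE_{i+1}$ and $\cK_i\cap\cE_i=\cK_i\cap\cE^{\rm ab}$, and so
\begin{equation}\label{eq:two}
\nu(\cK_i)\le\nu(\cE_i\cap\cE^{\rm ab})+\min\{b,\ \nu(\cE_{i+1})-\nu(\cE_i)\}.
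\end{equation}
Using the second term of the minimum and telescoping, we see that the sum of $\nu(\cK_i)$ over any $k'\ge1$ of these indices is at most
\begin{equation}\label{eq:tel}
(k'-1)\nu(\cE^{\rm ab})+\nu(\cE(A))\le k'(h+\pi)+b.
\end{equation}

At the first index there is a saving. Put $R=R_{i_1}$ and
\[
\delta=\dim H^1(F,A)-\dim H^1(F/R,A),
\]
which is a multiple of $e$. The image of $H^1(F,X)$ in $\Hom_F(R,X)$ contains the image of $H^1(F,A^s)$, and by \eqref{eq:infres} the latter has dimension $s\delta$. Thus $\dim H^1(F/R,X)\le h-s\delta$, and \eqref{eq:two} gives $\nu(\cK_{i_1})\le h+\pi-s\delta+b$. We may apply \eqref{eq:tel} either to all $k$ indices or to all but the first. Since $\ker\res_i\cong X^F$, this gives
\begin{equation}\label{eq:type}
\sum_{A_i\cong A}\chi(\res_i)\le k\bigl((d-1)am+\pi\bigr)+\beta(A),\qquad\text{where }\beta(A)=\min\{b,\,2b-s\delta\}.
\end{equation}
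The term $k\pi$ vanishes unless $D=M\cong A$, when it is at most $m\theta$. It remains to account for the terms $\beta(A)$.

If $A$ is a chief factor of a finite quotient of $\Gamma$, then $\beta(A)\le m\,\nu(A)$ by \eqref{eq:b}, and we charge this to $\tau$. Suppose it is not, and put $H=F/C_F(A)$. No finite quotient of $F/R$ has $A$ as a chief factor, so $\Hom_F(C_F(A)/R,A)=0$ and $H^1(F/R,A)=H^1(H,A)$. Hence $\delta\ge a-\dim H^1(H,A)$. There are three cases.

\emph{Case $a=e$:} Here $H$ is cyclic of order prime to $p$, so $\delta\ge e$. Over $\overline{\F}_p$ the module $A$ is a direct sum of lines, so two copies of $A\wedge A$ split off from $A\otimes A$. Thus $2b\le se$ and $\beta(A)\le0$.

\emph{Case $a\ge3e$, or $a=2e$ and $H^1(H,A)=0$:} By Theorem~\ref{th:cfsg}(1) we have $\delta>e$. So $\delta\ge2e$, and $\beta(A)\le0$ by \eqref{eq:b}.

\emph{Case $a=2e$ and $H^1(H,A)\ne0$:} Now $H\le\GL_2(p^e)$ and $O_p(H)=O_{p'}(H)=1$. So $H$ is nonsolvable and contains no nontrivial scalar. As $H'\le\SL_2(p^e)$ has even order, $p=2$. By Dickson's list of subgroups of $\SL_2(2^e)$ and the irreducibility of $A$ over $\F_2$, we have $H=\SL_2(2^e)$ with $e\ge2$, and $A$ is the natural module. In particular $C_F(A)$ determines $A$, and $\beta(A)\le me=m\,\nu(H)$. Only $O(1)$ such modules have $e=2$. If $e\ge3$, then $H$ is either a quotient of $\Gamma$, and we charge $\beta(A)$ to $\tau$, or $F$-isomorphic to some $A_j$. In the latter case $\chi(\res_j)=0$ by \eqref{eq:nonab}, and we charge $\beta(A)$ to $A_j$. Different modules $A$ are charged to chief factors with different centralizers, so no factor is charged twice.

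Adding \eqref{eq:nonab} and \eqref{eq:type} over all factors proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hom}]
Suppose first that $\log_2|M|\ge1/\varepsilon$. Take $D=M$, so that $N_0=N$. By \eqref{eq:infres} and Theorem~\ref{th:cfsg}(2), $\dim\Hom_F(R_0,M)\le(d+19)m$. Since $\tau\le\nu(\Gamma)$ and $\theta\le\varepsilon\log_2|G|$, Lemma~\ref{lem:index} gives the result.

Only finitely many $F$-modules $M$ remain, so from now on constants may depend on $M$. Fix a lift $\rho\colon F\to\GL_m(\Z_p)$ of the action such that $\det\rho(F)$ is infinite. This is possible because $F$ is free. Take $D$ to be the corresponding divisible module, so that $\Gamma=\rho(F)$.

The $p$-adic Lie group $\Gamma$ acts irreducibly on $\Q_p^m$. In characteristic zero a tensor product of semisimple representations is semisimple (Chevalley), so $\Gamma$ acts semisimply on its Lie algebra $\mathfrak g\le\End(\Q_p^m)$. The trace is a nonzero invariant functional on $\mathfrak g$. Hence $\mathfrak g$ contains a nonzero $\Gamma$-invariant element $z$, which is invertible by Schur's lemma. After scaling, we may assume that $z$ has entries in $p^2\Z_p$ and that $\gamma=\exp z$ lies in $\Gamma$. Then $\gamma$ is central. Choose $c$ such that $p^cz^{-1}$ has entries in $\Z_p$. The exponential series shows that
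\begin{equation}\label{eq:div}
\gamma^{p^j}-1\ \text{ divides }\ p^{j+c}\ \text{ in }\End_\Gamma(D)\qquad(j\ge0).
\end{equation}

Since $\gamma$ is central, $\gamma-1$ kills $H^*(\Gamma,D)$, and hence so does $p^c$. Thus $D^F$ is finite and $H^1(F,D)\cong(\Q_p/\Z_p)^{(d-1)m}$. Also $H^2(\Gamma,D)$ is a quotient of $H^2(\Gamma,D[p^c])$, which is finite because $\Gamma$ is a compact $p$-adic Lie group~\cite{Laz65}. By \eqref{eq:infres}, the group $\cH=\Hom_F(R_0,D)$ is therefore the direct sum of a fixed finite group and at most $(d-1)m$ copies of $\Q_p/\Z_p$.

Let $p^j$ be the order of $\gamma$ in $\Gamma/\rho(N)=F/R_0N$, so that $j+\nu(R_0/N_0)\le\nu(G)$. As $N$ centralizes $R_0/N_0$, every element of $\ker\res=\Hom_F(R_0/N_0,D)$ takes values fixed by $\gamma^{p^j}$. By \eqref{eq:div} we get $\ker\res\le\cH[p^{j+c}]$, so $\nu(\ker\res)\le(d-1)mj+O(1)$. Now Lemma~\ref{lem:index} gives
\[
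\nu(\coker\res)\le(d-1)m\,\nu(G)+O(1).
\]
The image of $\res$ is a quotient of $\cH$, so it has $O(1)$ elements of order $p$. The same bound therefore holds for the dimension of $\Hom_F(N_0,M)=\Hom_F(N_0,D)[p]$. Finally, the kernel of $\Hom_F(N,M)\to\Hom_F(N_0,M)$ is $\Hom_F(\rho(N),M)$. This has dimension $O(1)$, since closed subgroups of $\GL_m(\Z_p)$ have boundedly many generators~\cite{DDMS99}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:all}, assuming Theorem~\ref{th:p}]
Put $L=\log_2n$. Every open normal subgroup of index $n$ is the last term of a chief series of $F$. The orders of the factors form an ordered factorization of $n$, and there are at most $n^2$ of these. Fix one. Given a term $N$ of the series, we count the choices for the next term $N^*$, where $q=|N:N^*|$ is prescribed.

If $q$ is not a prime power, then $N/N^*\cong S^t$ for one of at most $2\log_2q$ pairs $(S,t)$. The subgroup $N^*$ is the intersection of $N$ with the kernel of a homomorphism $F\to\Aut(S^t)$. Since $|\Aut(S^t)|\le|S|^{2t}t!\le q^{2+\log_2L}$, there are $q^{O(\log L)}$ choices.

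If $q=p^m$, then $M=N/N^*$ is a simple $\F_p[F/N]$-module. The number of possible modules is at most $\min\{n,p^{dm^2}\}\le q^{\sqrt{dL}}$. For each of them, Proposition~\ref{prop:hom} leaves at most $q^{(d-1)\nu(F/N)+\varepsilon L+C}$ choices for $N^*$.

For a fixed prime $p$, the intervals $[\nu(F/N),\nu(F/N)+m)$ attached to the steps with $q=p^m$ are disjoint subsets of $[0,\alpha_p)$. So the sum of $m\,\nu(F/N)$ over these steps is at most $\alpha_p^2/2$. Multiplying over all steps,
\[
a_d(n)\le n^{\varepsilon L+C+O(\sqrt L)}\prod_p p^{(d-1)\alpha_p^2/2}.
\]
As $\varepsilon$ is arbitrary, this is the upper bound.

Conversely, $f_d(n)\ge\prod_pf_d(p^{\alpha_p})$. By Theorem~\ref{th:p}, for each $\varepsilon>0$ there is $C'$ such that $\log_pf_d(p^\alpha)\ge(d-1)\alpha^2/2-\varepsilon\alpha^2-C'\alpha$ for all $p$ and $\alpha$. Since $\sum_p\alpha_p^2\log_2p\le L^2$, the lower bound follows. The last inequality is an equality when $n$ is a power of $2$. Together with \eqref{eq:fa}, this gives the final assertion of the theorem.
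\end{proof}

\section{Reduction to linear algebra}

From now on $F$ is the abstract free group on $x_1,\dots,x_d$. Let $I$ be the augmentation ideal of $\F_pF$ and let $Z_i=F\cap(1+I^i)$ be the Zassenhaus filtration, so that $[Z_i,Z_j]\le Z_{i+j}$ and $Z_i^p\le Z_{pi}$. By Lazard~\cite{Laz54}, $\bigoplus_iZ_i/Z_{i+1}$ is the free restricted Lie algebra on $d$ generators. In particular, if $\ell_i$ is the rank of $\gamma_i(F)/\gamma_{i+1}(F)$, then the image of $\gamma_i(F)$ in $Z_i/Z_{i+1}$ has dimension $\ell_i$, and $\dim Z_i/Z_{i+1}=\sum_{p^j\mid i}\ell_{i/p^j}$. Witt's formula gives, uniformly in $p$,
\begin{equation}\label{eq:witt}
\ell_i=d^i/i+O(d^{i/2}),\qquad \dim Z_i/Z_{i+1}=\ell_i+O(d^{i/2}).
\end{equation}

For $t\ge1$ put $\Lambda=\F_pF/I^{t+1}$. This is the free associative algebra on the elements $X_a=x_a-1$, truncated above degree $t$. Because $\ell_{i+1}/\ell_i$ is close to $d$, a few consecutive layers deep inside $F$ form an almost free $\Lambda$-module.

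\begin{lemma}\label{lem:free}
Let $1\le t\le c/2$, and put $g=\ell_c$ and $R=\gamma_c(F)Z_{c+t+1}$. Then
\begin{enumerate}
\item $R/Z_{c+t+1}\cong\Lambda^g/K$ as $F$-modules, where $K\le I\Lambda^g$ and $\dim K=O(gtd^t/c)$;
\item $|F:R|=p^h$, where $h=O(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Y=R/Z_{c+t+1}$. Since $c+t+1\le2c$, this group is elementary abelian. Under conjugation $I^jY$ is the image of $\gamma_{c+j}(F)$. So $Y$ is a $\Lambda$-module with
\[
\dim Y/IY=g,\qquad\dim Y\ge\ell_c+\dots+\ell_{c+t}.
\]
By Nakayama's lemma $Y\cong\Lambda^g/K$ with $K\le I\Lambda^g$. By \eqref{eq:witt},
\[
\dim K\le\sum_{j=0}^t(d^j\ell_c-\ell_{c+j})=\sum_{j=0}^t\frac{j\,d^{c+j}}{c(c+j)}+O(d^{c/2+t})=O(td^{c+t}/c^2),
\]
which proves (1). Similarly,
\[
h=\sum_{i\le c+t}\dim Z_i/Z_{i+1}-\dim Y\le\sum_{i<c}\ell_i+O(d^{(c+t)/2})=O(g).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:reduction}
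In the notation of Lemma~\ref{lem:free}, let $n$ and $\Delta$ be positive integers. Suppose that $\Lambda^g$ has at least $T$ submodules that contain $K$ and have codimension between $n-h-\Delta$ and $n-h$. Then $a_d(p^n)\ge Tp^{-n\Delta}$.
\end{proposition}

\begin{proof}
These submodules correspond to distinct normal subgroups $N$ of $F$ with $Z_{c+t+1}\le N\le R$ and $p^{n-\Delta}\le|F:N|\le p^n$. The quotients $F/Z_i$ are finite $p$-groups of unbounded order, so each $N$ contains a normal subgroup $N^*$ of $F$ of index exactly $p^n$. The subgroup $N/N^*$ of $F/N^*$ can be generated by $\Delta$ elements, so each $N^*$ arises from at most $p^{n\Delta}$ subgroups $N$.
\end{proof}

\section{Degenerate layers of random bilinear maps}

By Proposition~\ref{prop:reduction}, it remains to find many submodules of $\Lambda^g$ that contain a given small subspace. Let $g\ge w\ge t\ge2$ be integers, and let
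\[
V=V_0\oplus V_1\oplus\dots\oplus V_t,\qquad V_0=\F_p^g,\qquad V_1=\dots=V_t=\F_p^w.
\]
Write $v=g+tw$ for the dimension of $V$, and $V_{\ge j}$ for $V_j\oplus\dots\oplus V_t$. Let $W=\F_p^d$ have basis $e_1,\dots,e_d$. Let $\cB$ be the space of bilinear maps $B\colon W\times V\to V$ such that $B(W,V_j)\le V_{\ge j+1}$ for all $j$. Here $B(W,U)$ denotes the span of the values of $B$ on $W\times U$, and $V_{\ge t+1}=0$. Counting components gives
\begin{equation}\label{eq:dimB}
\dim\cB\ge d\binom t2w^2.
\end{equation}

Each $B\in\cB$ makes $V$ a $\Lambda$-module, with $X_a$ acting as $B(e_a,\cdot)$. Let $\psi_B\colon\Lambda^g\to V$ be the module homomorphism taking the free generators to the standard basis of $V_0$. Let $B_j\colon W\times V_{j-1}\to V_j$ be the indicated component of $B$, and define
\[
U_0=V_0,\qquad U_j=B_j(W,U_{j-1})\le V_j.
\]
Then $\psi_B(I^j\Lambda^g)$ lies in $V_{\ge j}$, and its projection to $V_j$ is $U_j$. Put $\kappa=\lfloor w/t\rfloor$, and call $B$ \emph{degenerate} if $\dim U_j\le w-\kappa$ for some $j\ge1$.

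We need Warning's second theorem~\cite{War35}: if polynomials over $\F_p$ with degrees summing to $\sigma$ have a common zero, then a uniformly random point is a common zero with probability at least $p^{-\sigma}$.

\begin{proposition}\label{prop:random}
Let $K\le I\Lambda^g$ be a subspace of dimension $r$, and let $B\in\cB$ be uniformly random. Then
\begin{enumerate}
\item $B$ is degenerate with probability at most $4tp^{-\kappa w/2}$;
\item $K\le\ker\psi_B$ with probability at least $p^{-trv}$;
\item if $B$ is nondegenerate, then $\ker\psi_B$ has codimension between $v-w$ and $v$, and at most $p^{\binom t2w^2+(d+3)gv}$ maps $B'\in\cB$ have $\ker\psi_{B'}=\ker\psi_B$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), we bound the probability that $j$ is the first index at which $B$ degenerates. Condition on $B_1,\dots,B_{j-1}$. These determine $U_{j-1}$, and we may assume that $\dim U_{j-1}\ge w-\kappa$. For a fixed subspace $H\le V_j$ of codimension $\kappa$,
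\[
\Pr\bigl(B_j(W,U_{j-1})\le H\bigr)=p^{-d\kappa\dim U_{j-1}}\le p^{-2\kappa(w-\kappa)}.
\]
There are fewer than $4p^{\kappa(w-\kappa)}$ such subspaces $H$. As $\kappa\le w/2$, the probability that $\dim U_j\le w-\kappa$ is therefore at most $4p^{-\kappa w/2}$. Summing over $j$ gives (1).

For (2), apply $\psi_B$ to a basis of $K$. The coordinates of the images are $rv$ polynomials of degree at most $t$ in the coordinates of $B$. They all vanish at $B=0$, because $K\le I\Lambda^g$. So (2) follows from Warning's theorem.

For (3), put $Q=\Lambda^g/\ker\psi_B$. We have $\dim I^jQ\ge\sum_{i\ge j}\dim U_i$ for each $j$. Since $B$ is nondegenerate and $t\kappa\le w$, it follows that $v-w\le\dim Q\le v$ and
\[
\dim Q/I^{j+1}Q\le v-(t-j)(w-\kappa)\le g+(j+1)w\qquad(0\le j\le t).
\]
Suppose that $\psi_{B'}$ has the same kernel as $\psi_B$. Its $V_j$-component is a linear map that factors through $Q/I^{j+1}Q$. Hence the number of possibilities for $\psi_{B'}$ is at most $p$ to the power
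\[
\sum_{j=0}^t\bigl(g+(j+1)w\bigr)\dim V_j=(g+w)v+\binom{t+1}2w^2\le\binom t2w^2+3gv.
\]
The identity $B'(e_a,\psi_{B'}(y))=\psi_{B'}(X_ay)$ determines $B'$ on $W\times\psi_{B'}(\Lambda^g)$. As $\psi_{B'}(\Lambda^g)$ has codimension at most $w\le g$ in $V$, at most $p^{dgv}$ choices for $B'$ remain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:p}]
The upper bound is Lemma~\ref{lem:upper}. For the lower bound we may assume that $n$ is large in terms of $d$. Put
\[
t=\left\lfloor\tfrac12\log_d\log n\right\rfloor,
\]
and let $c$ be least such that $g=\ell_c\ge n/t$. By \eqref{eq:witt}, $g=O(n/t)$ and $c\sim\log_dn$. Lemma~\ref{lem:free} provides $h$ and $K$ with
\[
h=O(n/t),\qquad r=\dim K=O\bigl(n/\sqrt{\log n}\bigr).
\]
Put $w=\lfloor(n-h-g)/t\rfloor$. Then $t\le w\le g$ and $tw=n-O(n/t)$, and $n-h-t\le v\le n-h$.

The exponents in parts (1) and (2) of Proposition~\ref{prop:random} satisfy
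\[
\frac{\kappa w}2\sim\frac{n^2}{2t^3},\qquad trv=O\left(\frac{tn^2}{\sqrt{\log n}}\right)=o\left(\frac{n^2}{t^3}\right).
\]
So with probability at least $\frac12p^{-trv}$ the map $B$ is nondegenerate and has $K\le\ker\psi_B$. By \eqref{eq:dimB} and Proposition~\ref{prop:random}(3), the number $T$ of distinct submodules $\ker\psi_B$ arising from these maps satisfies
\[
\log_pT\ge(d-1)\binom t2w^2-(d+3)gv-trv-1=\frac{d-1}2n^2-O(n^2/t).
\]
Each of them has codimension between $n-h-(w+t)$ and $n-h$. Proposition~\ref{prop:reduction} with $\Delta=w+t$, together with \eqref{eq:fa}, now gives
\[
\log_pf_d(p^n)\ge\frac{d-1}2n^2-O(n^2/t).
\]
None of the implied constants depends on $p$, so the theorem follows.
\end{proof}

\section{Open problems}

We end with two questions that our arguments leave open. The construction uses only $O(\log\log n)$ layers, because beyond that depth the bound on $\dim K$ in Lemma~\ref{lem:free} exceeds $n$. We do not know whether this reflects the truth.

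\begin{question}
For fixed $d$ and $p$, does $\frac12(d-1)n^2-\log_pf_d(p^n)$ have order of magnitude $n^2/\log\log n$?
\end{question}

The factor $d-1$ in Theorem~\ref{th:all} is minus the Euler characteristic of the free group. This suggests a count of the regular covers of a surface.

\begin{question}
Does the fundamental group of a closed orientable surface of genus $g\ge2$ have $n^{(g-1+o(1))\log_2n}$ normal subgroups of index at most $n$?
\end{question}

\end{document}
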